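\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathbb V}
\newcommand{\HH}{\mathcal H}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\J}{\mathcal J}
\newcommand{\K}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\newcommand{\frin}{(-\Delta)^s_\infty}
\DeclareMathOperator{\Lip}{Lip}

\title{Gradient regularity for the infinity fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The infinity fractional Laplacian of Bjorland, Caffarelli and Figalli, and its mean value kernel, are integrals along the direction of the gradient. Yet the viscosity solutions of the equation were not known to be differentiable. We prove that in the plane they are of class $C^{1,\alpha}$, for every $s\in(1/2,1)$. In any dimension we obtain the same regularity for $s$ close to $1$, with estimates that are uniform as $s\to1^-$. For all $s$ and in all dimensions, solutions are locally Lipschitz and their blow-ups are linear. A bounded right hand side is allowed, and no regularity of the exterior datum is needed.
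\end{abstract}
\maketitle

\section{Introduction}

The mean value property characterizes harmonic functions, and it also shows at once that they are smooth. For nonlinear operators these two facts come apart. Manfredi, Parviainen and Rossi \cite{MPR} proved that $\Delta_\infty u:=\langle D^2u\nabla u,\nabla u\rangle=0$ if and only if
\[
u(x)=\frac12\Big(\max_{\overline{B_r(x)}}u+\min_{\overline{B_r(x)}}u\Big)+o(r^2)
\]
in the viscosity sense, but the regularity of such functions is a much harder matter. Crandall and Evans \cite{CE} showed that their blow-ups are linear, and Evans and Smart \cite{ESm} that they are everywhere differentiable. In the plane, they are $C^1$ by Savin \cite{Sav} and $C^{1,\alpha}$ by Evans and Savin \cite{ESa}; see the preprint \cite{Xu} for the exponent $1/3$. In higher dimensions, a $C^{1,\alpha}$ estimate appeared only in the very recent preprint \cite{OAI}.

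A nonlocal counterpart of $\Delta_\infty$ was derived from a tug-of-war game by Bjorland, Caffarelli and Figalli \cite{BCF}. For $s\in(1/2,1)$ and $\nabla u(x)\ne0$ it reads
\begin{equation}\label{op}
\frin u(x)=\int_0^\infty\frac{2u(x)-u(x+\rho\nu)-u(x-\rho\nu)}{\rho^{1+2s}}\,d\rho,\qquad \nu=\frac{\nabla u(x)}{|\nabla u(x)|}.
\end{equation}
Bucur and Squassina \cite{BS} characterized the solutions of $\frin u=0$ by the expansion $u=\mathscr M_r^{s,\infty}u+o(r^{2s})$ in the viscosity sense, where
\begin{equation}\label{mean}
\mathscr M_r^{s,\infty}u(x)=\frac{\sin\pi s}{\pi}\,r^{2s}\int_r^\infty\frac{u(x+\rho\nu)+u(x-\rho\nu)}{\rho(\rho^2-r^2)^s}\,d\rho .
\end{equation}
Other expansions are given in \cite{DEL}, and the evolution problem is studied in \cite{DEJV}.

Both \eqref{op} and \eqref{mean} involve $\nabla u$, so one would like to know whether a solution has a gradient, and whether this gradient is continuous. The paper \cite{BCF} gives H\"older continuity of solutions, and Lipschitz continuity for a monotone double obstacle problem. To our knowledge, no interior $C^1$ result was available for any $s$ and any $n\ge2$. For the variational fractional $p$-Laplacian the analogous question was answered in \cite{GJS} for $2\le p<2/(1-s)$, by methods that rely on an energy.

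We assume $n\geq2$, and we measure the size of $u$ by
\[
\|u\|_s:=\sup_{x\in\R^n}(1+|x|)^{-s-1/2}|u(x)|.
\]

\medskip
\textbf{Main result 1.} \emph{Let $s\in(1/2,1)$ and let $|\frin u|\le\Lambda$ in an open set $\Omega\subset\R^n$, in the viscosity sense. Then $u$ is locally Lipschitz in $\Omega$, and every blow-up of $u$ at a point of $\Omega$ is linear.}
\medskip

This is Theorem \ref{thmlip}. It prepares the central result of the paper, Theorem \ref{thmmain}.

\medskip
\textbf{Main result 2.} \emph{There are numbers $s_0(n)<1$, with $s_0(2)=1/2$, with the following property. If $s\in(s_0(n),1)$ and $|\frin u|\le\Lambda$ in $B_1\subset\R^n$ in the viscosity sense, then
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\big(\|u\|_s+(1-s)\Lambda\big).
\]
The constants $\alpha>0$ and $C$ depend only on $n$ and $s$, and only on $n$ when $s$ is close to $1$.}
\medskip

Thus the theorem of Evans and Savin holds for the whole family of operators \eqref{op}. We deduce a Liouville theorem, and $C^1$ convergence to infinity harmonic functions as $s\to1^-$ (Corollary \ref{cor}). A nonlocal version of Aronsson's example shows that $\alpha\le(2s-1)/(2s+1)$ (Remark \ref{aron}). Our $\alpha$ is not explicit, nor is $s_0(n)$ for $n\ge3$. The continuity of the gradient for $n\ge3$ and $s\le s_0(n)$ remains open.

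The local proofs do not carry over. The planar arguments of \cite{Sav,ESa} are topological, and they need a maximum principle on connected components, which a nonlocal operator lacks. Nor does the case of $s$ close to $1$ follow from the estimate of \cite{OAI} by the usual approximation scheme, since subtracting an affine function changes the equation.

Our starting point is that $|\nabla u|^{2s}\frin u$ is an integral over the jumps $\pm\rho\nabla u$, which are \emph{linear} in the gradient. As a consequence, the supremum over translations of a combination $\sum m_iu(x_i)$ that annihilates affine functions is itself a subsolution of an equation of the same type. In the plane we apply this to four points, and an explicit barrier replaces the topology. For $s\to1^-$ we prove a rigidity theorem that uses this property alone.

Two of these ideas are present, for $\Delta_\infty$, in \cite{OAI}: moving three points along their own gradients, and maximizing the ratio between a Jensen defect and a standard deviation. There, rigidity is proved for a single solution of the limit equation of \cite{ESa}, through its quadratic envelopes. We do not construct such a solution, and we use no result of \cite{OAI}. The Lipschitz estimate follows the method of Ishii and Lions \cite{IL}; see \cite{BCCI} for its use with nonlocal operators.

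The paper is organized as follows. Section \ref{sec2} contains the viscosity setting and Main result 1. Section \ref{sec3} is devoted to Main result 2. Some elementary estimates are collected in Appendix \ref{app}.

\section{The infinity fractional Laplacian}\label{sec2}

\subsection{Viscosity setting}
We write $A[v]=\langle Av,v\rangle$ for a symmetric matrix $A$, and
\[
\delta_hu(x)=u(x+h)+u(x-h)-2u(x),\qquad d\mu_s=(2-2s)\rho^{-1-2s}d\rho .
\]
We fix $\beta\in(0,1/4]$ and always assume $2s-1\ge2\beta$; for $s\ge3/4$ we take $\beta=1/4$. Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$ and $\beta$. Note that
\[
\int_0^a\rho^2\,d\mu_s=a^{2-2s},\qquad \int_1^\infty\rho^{1+\beta}\,d\mu_s\le C(1-s).
\]

\begin{definition}
Let $u\colon\R^n\to\R$ be a Borel function, continuous in $\Omega$, with $\|u\|_s<\infty$. We say that $|\frin u|\le\Lambda$ in $\Omega$ in the viscosity sense if the following holds. Let $\varphi\in C^2$ touch $u$ strictly from above (below) at $x$ in a ball $B_r(x)\Subset\Omega$, with $\nabla\varphi(x)\neq0$. Then the function $v$ equal to $\varphi$ in $B_r(x)$ and to $u$ elsewhere satisfies $\frin v(x)\le\Lambda$ (respectively $\frin v(x)\ge-\Lambda$).
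\end{definition}

Nothing is required when $\nabla\varphi(x)=0$, so our results apply whichever convention is adopted at critical points. We work with a truncated form of the inequality.

\begin{definition}
A function $u\in C(\overline{B_{2R}})$ belongs to $\HH_s(R,K)$ if, whenever a $C^2$ function with gradient $\xi\ne0$ at $x\in B_R$ touches $u$ from above (below) at $x$,
\[
\int_0^R\delta_{\rho\xi/|\xi|}u(x)\,d\mu_s\ge-K\qquad(\text{respectively }\le K).
\]
\end{definition}

The integral makes sense, because the integrand is bounded on one side by a multiple of $\rho^2$. Shrinking the ball in the first definition, we see that
\begin{equation}\label{trunc}
|\frin u|\le\Lambda\ \text{ in }B_3\quad\Longrightarrow\quad u\in\HH_s\big(1,C\|u\|_s+2(1-s)\Lambda\big).
\end{equation}
If $u\in\HH_s(R,K)$ is $L$-Lipschitz and $|x_0|+rR'\le R$, then a change of variables and the bound $|\delta_hu|\le2L|h|$ give, for $\lambda>0$,
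\begin{equation}\label{scal}
\frac{u(x_0+r\,\cdot)}{\lambda r}\in\HH_s\Big(R',\ \frac{Kr^{2s-1}+\beta^{-1}L(R')^{1-2s}}{\lambda}\Big).
\end{equation}

\begin{lemma}\label{stab}
Fix $s$. Let $v_k+a_k\cdot x\in\HH_s(R_k,K_k)$, with $R_k\to\infty$ and $K_k\to0$. Assume that $|v_k|\le C(1+|x|)^{1+\beta}$ and $v_k\to v$ locally uniformly. Let $\varphi\in C^2$ touch $v$ from above at $x$. Then
\[
\int_0^\infty\delta_{\rho\nu}v(x)\,d\mu_s\ge0
\]
in each of the following cases: $a_k=0$, $\nabla\varphi(x)\ne0$ and $\nu=\nabla\varphi(x)/|\nabla\varphi(x)|$; or $|a_k|\to\infty$ and $a_k/|a_k|\to\nu$. The opposite inequality holds for contact from below.
\end{lemma}

\begin{proof}
We may assume that the contact is strict. The maximum of $v_k-\varphi$ in a fixed small ball is then attained at points $x_k\to x$, and the directions $\nu_k$ of $\nabla\varphi(x_k)+a_k$ tend to $\nu$. Since $\delta_{\rho\nu_k}v_k(x_k)$ is bounded above by a fixed multiple of $\min\{\rho^2,\rho^{1+\beta}\}$, Fatou's lemma applies.
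\end{proof}

\subsection{Lipschitz continuity and blow-ups}

\begin{lemma}\label{il}
Let $R\ge1$ and $u\in\HH_s(R,K)$. Assume that, for some $m,\gamma\ge0$,
\begin{equation}\label{ilh}
u(x)-u(y)\le m|x-y|+\gamma(1+|x|+|y|)^{1+\beta}\qquad\text{for }x,y\in B_{2R}.
\end{equation}
Then $\Lip(u;B_{1/2})\le m+C_0(\gamma+K)$, where $C_0=C_0(\beta)$.
\end{lemma}

\begin{proof}
By homogeneity it is enough to prove $\Lip(u;B_{1/2})\le m+C_0$ when $\gamma,K\le1$. Set
\[
\phi(t)=t-t^{1+\beta},\qquad d(x)=1-|x|^2,\qquad \Theta(x,y)=|x-y|/d(x).
\]
Let $t_0=t_0(\beta)\le1/8$ be small, so that in particular $\phi'\ge1/2$ on $[0,2t_0]$, and let $M=8/t_0$. It suffices to show that
\[
W(x,y)=u(x)-u(y)-m|x-y|-M\phi(\Theta(x,y))\le0\qquad\text{on }\{|x|<1,\ \Theta\le2t_0\}.
\]
On this set $y\in B_1$. By \eqref{ilh}, $W\le0$ where $\Theta\ge t_0$, and by continuity $\limsup W\le0$ as $|x|\to1$. If the claim fails, $W$ has therefore a positive maximum at a point $(x,y)$ with $t:=\Theta(x,y)\in(0,t_0)$.

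Write $d=d(x)$, $e=(x-y)/|x-y|$ and $a=M\phi'(t)/d$. Then $u$ is touched from below at $y$ with gradient $(m+a)e$, and from above at $x$ with gradient $(m+a)e+2atx$. The direction $\nu$ of the latter satisfies
\begin{equation}\label{nue}
|\nu-e|\le4t,\qquad md\,|\nu-e|\le4Mt .
\end{equation}
With $A(\tau)=\delta_{\tau d\nu}u(x)-\delta_{\tau de}u(y)$, the two inequalities give
\begin{equation}\label{ila}
\int_0^{R/d}A\,d\mu_s\ge-2d^{2s}\ge-2 .
\end{equation}

Along the paths $(x+\tau d\nu,\,y\pm\tau de)$, the function subtracted in $W$ equals
\[
\Psi_\pm=md\,l_\pm+M\phi(l_\pm q),\qquad l_\pm(\tau)=|te+\tau(\nu\mp e)|,\qquad q(\tau)=(1-2\tau x\cdot\nu-\tau^2d)^{-1}.
\]
By maximality, $A(\tau)\le\delta_\tau\Psi_\pm(0)$ as long as the path stays in our set. Where $l_\pm\ge t/2$ we have $0\le l_\pm''\le8|\nu-e|^2/t$, hence $l_\pm''\le Ct$ and $md\,l_\pm''\le CMt$. We distinguish three ranges, with $c$ small.

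For $|\tau|\le ct$ we have $l_-q\in[t/2,2t]$, $(l_-q)'\ge1$ and $|(l_-q)''|\le C$. Hence $A\le-cMt^{\beta-1}\tau^2$ if $t_0$ is small.

For $|\tau|\le c$ we have $l_+q\in[t/2,2t]$ and $|(l_+q)''|\le C$. Since $\phi$ is concave, $A\le CM\tau^2$.

For $\tau\ge c$ we use \eqref{ilh}, \eqref{nue} and $u(x)-u(y)\ge m|x-y|$, and get $A\le CM\tau^{1+\beta}$.

The integral in \eqref{ila} is thus at most $M(C-ct^{1+\beta-2s})\le M(C-ct_0^{-\beta})$. For small $t_0$ this is a contradiction.
\end{proof}

\begin{lemma}\label{lin}
Fix $s$. Let $v_k\in\HH_s(R_k,K_k)$ be $1$-Lipschitz, with $v_k(0)=0$, $R_k\to\infty$, $K_k\to0$ and $\Lip(v_k;B_{1/2})\to1$. Then a subsequence converges locally uniformly to $e\cdot x$, for some unit vector $e$.
\end{lemma}

\begin{proof}
Let $v_k\to v$ along a subsequence. We claim that $v(x)-v(y)=|x-y|$ for some $x\ne y$. Otherwise, set $\eta=1/(2C_0)$. There is $m\in(0,1)$ such that, for large $k$, $v_k(x)-v_k(y)\le m|x-y|$ on the compact set $\{|x-y|\ge\eta,\ |x|+|y|\le\eta^{-1/\beta}\}$. Outside this set, $|x-y|\le\eta(1+|x|+|y|)^{1+\beta}$. So \eqref{ilh} holds with $\gamma=(1-m)\eta$, and $\Lip(v_k;B_{1/2})\le(1+m)/2+o(1)$, against the assumption.

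Let $e=(x-y)/|x-y|$. At the interior points of the segment $[y,x]$, the cones $v(y)+|\cdot-y|$ and $v(x)-|\cdot-x|$ touch $v$ from above and from below. By Lemma \ref{stab}, $\int_0^\infty\delta_{\rho e}v\,d\mu_s=0$ at these points. The function $g(\tau)=\tau-v(y+\tau e)$ is nondecreasing, and is constant on $[0,|x-y|]$. Subtracting the identities at two interior points $\tau_1<\tau_2$, we find
\[
\int_0^\infty\sum_\pm\big(g(\tau_2\pm\rho)-g(\tau_1\pm\rho)\big)\,d\mu_s=0 .
\]
Hence $g$ is constant on $\R$. Letting $\tau\to\pm\infty$ in $|v(y+z)-v(y)-\tau|\le|z-\tau e|$, we get $v(y+z)=v(y)+e\cdot z$.
\end{proof}

\begin{theorem}\label{thmlip}
Let $s\in(1/2,1)$ and let $|\frin u|\le\Lambda$ in $B_1$ in the viscosity sense. Then
\[
\Lip(u;B_{3/4})\le C\big(\|u\|_s+(1-s)\Lambda\big).
\]
If $x_0\in B_1$ and $r_k\to0^+$, every locally uniform limit of $(u(x_0+r_k\,\cdot)-u(x_0))/r_k$ is linear.
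\end{theorem}

\begin{proof}
The estimate, and local Lipschitz continuity in $B_1$, follow from \eqref{trunc} and Lemma \ref{il} with $m=0$, applied in small balls. Let $S_k=\Lip(u;B_{2\sqrt{r_k}}(x_0))$, which tends to $S=\lim_{r\to0}\Lip(u;B_r(x_0))$. If $S=0$ the blow-up vanishes. If $S>0$, then by \eqref{scal} Lemma \ref{lin} applies to $(u(x_0+r_k\,\cdot)-u(x_0))/(S_kr_k)$, with $R_k=r_k^{-1/2}$.
\end{proof}

\section{H\"older continuity of the gradient}\label{sec3}

We will estimate second differences by induction on the scale. A failure of the inductive step produces a sequence of the following kind.

\begin{definition}
A sequence of $L_k$-Lipschitz functions $f_k\in\HH_{s_k}(R_k,K_k)$ is admissible if
\[
L_k\to\infty,\qquad K_kL_k^2\to0,\qquad R_k^\beta\ge L_k^2,
\]
and there are $\alpha_k\in(0,\beta]$, with $\alpha_k\to0$, such that $|\delta_hf_k(x)|\le(1+|h|)^{1+\alpha_k}$ whenever $x\pm h\in B_{2R_k}$.
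\end{definition}

\begin{theorem}\label{decay}
Let $f_k$ be admissible, and assume one of the following:
\begin{itemize}
\item[(a)] $n=2$, $s_k=s$ is fixed, and $\operatorname{osc}_{B_1}f_k\ge L_k/8$;
\item[(b)] $s_k\to1$.
\end{itemize}
Then $\sup_{|h|\le1}|\delta_hf_k(0)|\to0$.
\end{theorem}

The proof takes up the next three subsections. We may pass to subsequences freely. Note that $R_k\ge L_k^8$. By Proposition \ref{whit}, for $|x|\le R_k/2$ there is an affine function $\ell_{k,x}$ such that
\begin{equation}\label{growth}
|f_k-\ell_{k,x}|\le C(1+|\cdot-x|)^{1+\beta}\qquad\text{in }B_{R_k}(x).
\end{equation}

\subsection{An asymptotic inequality}
Fix nonzero real \emph{masses} $m_1,\dots,m_N$ with $\bar m:=\sum m_i\ne0$. Define
\[
\V=\Big\{y\in(\R^n)^N:\ \sum m_iy_i=0\Big\},\qquad f[y]=\sum_{i=1}^Nm_i\big(f(y_i)-f(0)\big).
\]
For $y\in\V$, adding an affine function to $f$ does not change $f[y]$. The bilinear form $(y,y')=\sum m_i\,y_i\cdot y_i'$ may be indefinite, but it is nondegenerate on $\V$, because $\bar m\neq0$. The \emph{velocity} of a function $\Phi$ at $y\in\V$ is its gradient for this form, that is, the vector $v\in\V$ with $d\Phi(y)=(v,\cdot)$.

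Extend $f_k$ to an $L_k$-Lipschitz function on $\R^n$. Given $\bar x$ with $|\bar x|\le L_k^4$, set
\[
U_k(y)=\max_{x,x_0\in\R^n}\Big\{\sum_{i=1}^Nm_i\big(f_k(x+y_i)-f_k(x_0)\big)-L_k^3|x_0-x|^2-L_k^{-5}|x_0-\bar x|^2\Big\}.
\]
In the next lemma $y$ ranges in a bounded subset of $\V$, and $C$ depends also on this set and on the masses.

\begin{lemma}\label{super}
For large $k$ there is $x$, with $|x-\bar x|\le CL_k^3$, such that
\begin{equation}\label{sand}
f_k(\bar x+\cdot)[y]\le U_k(y)\le f_k(x+\cdot)[y]+C/L_k .
\end{equation}
If a $C^2$ function $\Phi$ touches $U_k$ from above at $y$, with velocity $v$, then
\begin{equation}\label{supk}
\int_0^T\delta_{\rho v}U_k(y)\,d\mu_{s_k}\ge-o(1)-C\int_T^\infty(1+\rho|v|)^{1+\beta}\,d\mu_{s_k}.
\end{equation}
Here $o(1)\to0$ as $k\to\infty$, uniformly in $\bar x$, $y$, $\Phi$ and in bounded $T>0$.
\end{lemma}

\begin{proof}
We drop the index $k$. Let $(x,x_0)$ be a maximizer and $b=x_0-x$. The sum in the definition of $U_k$ is at most $CL(1+|b|)$ in absolute value. Comparing with the choice $x=x_0=\bar x$, we get the first inequality in \eqref{sand} and $|x_0-\bar x|\le CL^3$. Varying $x$ alone gives $|b|\le CL^{-2}$. This proves the second inequality.

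Let $x_i=x+y_i$ and $m_0=-\bar m$. We use $X=(x_0,\dots,x_N)$ as independent variables; then $x=\sum_{i\ge1}m_ix_i/\bar m$, $y$ and $b$ are linear functions of $X$. Put
\[
F(X)=\sum_{i=0}^Nm_if(x_i),\qquad P(X)=L^3|b|^2+L^{-5}|x_0-\bar x|^2 .
\]
The function $F-P-\Phi(y)$ has a local maximum at $X$. So $f$ is touched at $x_i$, from above if $m_i>0$ and from below if $m_i<0$, with gradient
\[
\xi_i=v_i-\frac{2L^3b}{\bar m}\quad(i\ge1),\qquad \xi_0=-\frac{2L^3b+2L^{-5}(x_0-\bar x)}{\bar m}.
\]
In particular $|\xi_i|\le L$. Along the line $X+\rho\xi$, the variable $y$ moves with velocity $v$, while $b$ moves with velocity $O(L^{-2})$. Therefore $\delta_{\rho\xi}P(X)\le C\rho^2/L$.

Let $\tau=R/L^2$, so that $\tau^{2\beta}\ge L^3$. If $\xi_i\ne0$, a change of variables gives
\[
\operatorname{sgn}(m_i)\int_0^\tau\delta_{\rho\xi_i}f(x_i)\,d\mu_s\ge-|\xi_i|^{2s}\big(K+CL(\tau|\xi_i|)^{1-2s}\big)\ge-L^2K-CL^2\tau^{-2\beta}.
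\]
If $\xi_i=0$ the integral vanishes. Summing over $i$,
\[
\int_0^\tau\delta_{\rho\xi}F(X)\,d\mu_s\ge-o(1).
\]
For $\rho\le T$ we use $F(X\pm\rho\xi)\le U_k(y\pm\rho v)+P(X\pm\rho\xi)$, which is an equality at $\rho=0$. It gives $\delta_{\rho\xi}F(X)\le\delta_{\rho v}U_k(y)+C\rho^2/L$.

For all $0\le\rho\le\tau$, the points of $X\pm\rho\xi$ lie in $B_{CR/L}$. Replacing $x_0$ by $x$ and using \eqref{growth}, we find
\[
|F(X\pm\rho\xi)|\le C(1+\rho|v|)^{1+\beta}+C\rho/L .
\]
We use this for $\rho>T$. The last term is absorbed by the previous one when $\rho\le1$, and its integral over $\rho\ge1$ is $o(1)$. This proves \eqref{supk}.
\end{proof}

The first application provides compactness.

\begin{lemma}\label{hold}
For large $k$, we have $|\delta_hf_k(\bar x)|\le L_k^{-1}+C|h|^\beta$ whenever $|\bar x|\le L_k^4$ and $|h|\le1$.
\end{lemma}

\begin{proof}
Take the masses $(1,1)$ or $(-1,-1)$, and identify $y=(h,-h)$ with $h$. Directly from the definition, $U_k(0)\le1/L_k$, and by \eqref{sand}, $U_k\le C$ on $\overline{B_1}$. It suffices to show that $U_k(h)-M|h|^\beta\le1/L_k$ on $\overline{B_1}$, for a large constant $M$.

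Otherwise the maximum is attained at a point with $0<|h|\le1/4$. The velocity of $M|h|^\beta$ there is parallel to $h$, and has length $w=M\beta|h|^{\beta-1}/2\ge1$. Take $T=1/(2w)$ in \eqref{supk}. The right hand side is at least $-Cw^{2s_k}$. The left hand side is at most
\[
M|h|^{\beta-2s_k}w^{2s_k}\int_0^{1/(2|h|)}\big(|1+\rho|^\beta+|1-\rho|^\beta-2\big)\,d\mu_{s_k}\le-cMw^{2s_k},
\]
by \eqref{A1}, since the integrand is positive for $\rho\ge2$. This is impossible for large $M$.
\end{proof}

Let $\F$ be the set of all locally uniform limits of subsequences of $f_k(x_k+\cdot)-\ell_k$, where $x_k=o(L_k^4)$ and the $\ell_k$ are affine. For any such $x_k$, the functions $(f_k-\ell_{k,x_k})(x_k+\cdot)$ are locally bounded by \eqref{growth}. By Lemma \ref{hold} and \eqref{march}, their increments are locally $O(|h|^\beta+1/L_k)$. So they have a convergent subsequence, and \emph{Theorem \ref{decay} will follow if all elements of $\F$ are affine}.

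The class $\F$ is invariant under translations and under addition of affine functions. By a diagonal argument it is closed. Its elements satisfy
\begin{equation}\label{Fb}
|\delta_hf|\le1+|h|,\qquad|\delta_hf|\le C(|h|^\beta+|h|),
\end{equation}
and $\F$ is compact modulo affine functions. For any choice of masses we thus obtain a continuous function
\[
U(y)=\max_{f\in\F}f[y],\qquad y\in\V .
\]

\begin{proposition}\label{limit}
Let $\Phi\in C^2$ touch $U$ from above at $y$, with velocity $v$. If $s_k=s$ is fixed, then
\begin{equation}\label{NL}
\int_0^\infty\delta_{\rho v}U(y)\,d\mu_s\ge0 .
\end{equation}
If $s_k\to1$, then
\begin{equation}\label{LOC}
D^2\Phi(y)[v]\ge0 .
\end{equation}
\end{proposition}

\begin{proof}
Adding a quartic term to $\Phi$, we make the contact strict. Choose a subsequence and points $\bar x_k=o(L_k^4)$ with $f_k(\bar x_k+\cdot)[y]\to U(y)$, and use these points to define $U_k$. By \eqref{sand} and compactness, $U_k(y)\to U(y)$, and $\limsup U_k(y_k')\le U(y')$ whenever $y_k'\to y'$. So $U_k-\Phi$ attains its maximum over a fixed neighborhood of $y$ at points $y_k\to y$, with $U_k(y_k)\to U(y)$. The velocities $v_k$ at $y_k$ tend to $v$, and $\delta_{\rho v_k}U_k(y_k)\le\delta_{\rho v_k}\Phi(y_k)$ for $\rho$ in a fixed interval $(0,T_0]$.

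If $s$ is fixed, we pass to the limit in \eqref{supk} by Fatou's lemma, and then let $T\to\infty$. If $s_k\to1$, we take $T=T_0$. The right hand side of \eqref{supk} tends to $0$, while $\int_0^{T_0}\delta_{\rho v_k}\Phi(y_k)\,d\mu_{s_k}\to D^2\Phi(y)[v]$.
\end{proof}

\subsection{The planar case}

\begin{proof}[Proof of Theorem \ref{decay} in case (a)]
By \eqref{growth}, $|\nabla\ell_{k,0}|\ge cL_k$ for large $k$. After passing to a subsequence and rotating, the directions of $\nabla\ell_{k,0}$ tend to $\nu=(1,0)$. If $x_k=o(L_k^4)$, comparing $\ell_{k,0}$ and $\ell_{k,x_k}$ on $B_{1+|x_k|}(x_k)$ gives
\[
|\nabla\ell_{k,x_k}-\nabla\ell_{k,0}|\le C(1+|x_k|)^\beta=o(L_k).
\]
Moreover $f_k(x_k+\cdot)\in\HH_s(R_k/2,o(1))$ by \eqref{scal}. So every $f\in\F$ satisfies the conclusions of Lemma \ref{stab} with the fixed direction $\nu$.

These inequalities pass to each line $\{x_2=a\}$: add $\pm j(x_2-a)^2$ to a test function of $x_1$, let $j\to\infty$, and use Fatou's lemma again. By comparison with its Poisson integral on intervals, $f(\cdot,a)$ is $s$-harmonic on $\R$. An entire $s$-harmonic function which is integrable against $(1+|x_1|)^{-1-2s}$ is affine \cite{Fall}. Hence $f(x)=A(x_2)x_1+g(x_2)$. By \eqref{Fb} the function $A$ is affine, and it is constant because $f$ has subquadratic growth. Thus, up to an affine function, each $f\in\F$ depends on $x_2$ only.

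Now take the masses $(-1,-1,1)$ and write $y=(z,\zeta,z+\zeta)$, so that
\[
f[y]=f(z+\zeta)-f(z)-f(\zeta)+f(0),\qquad(y,y)=2z\cdot\zeta .
\]
In the coordinates $(z,\zeta)$, the velocity of $\Phi$ is $(\nabla_\zeta\Phi,\nabla_z\Phi)$. Since $U$ depends only on the second components of $z$ and $\zeta$, from now on we regard $z,\zeta$ as real numbers.

Let $r=\min\{|z|,|\zeta|\}$ and $R=\max\{|z|,|\zeta|\}$. By \eqref{Fb} and Proposition \ref{mixed},
\[
U\le Cr^\beta+Cr\log(2+R).
\]
Choose $b\in(0,\beta]$ with $I(b)<0$, where $I$ is defined in \eqref{A2}. For $\eps>0$ let $\Phi=\eps|z||\zeta|^b$, so that $\Phi\ge\eps rR^b$. The sets $\{U-\Phi\ge\eta\}$, for $\eta>0$, are then compact and do not meet the axes.

If $U-\Phi$ is positive somewhere, it therefore has a global maximum at a point with $z\zeta\ne0$. The velocity there is $v=\kappa(bz,\zeta)$, with $\kappa=\Phi/(z\zeta)$. By \eqref{NL},
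\[
0\le\int_0^\infty\delta_{\rho v}U\,d\mu_s\le\int_0^\infty\delta_{\rho v}\Phi\,d\mu_s=\Phi\,|\kappa|^{2s}I(b)<0 .
\]
This contradiction shows that $U\le\Phi$ for all $\eps$, that is, $U\le0$. Taking $\zeta=\pm z$ and using translation invariance, we see that every $f\in\F$ is both concave and convex.
\end{proof}

\subsection{Asymptotics as $s\to1^-$}
We use comparison with cones \cite{CEG}: if $W$ is continuous on a Euclidean space and $\Delta_\infty W\ge0$ in the viscosity sense, then
\begin{equation}\label{cones}
W(y)-W(y')\le\frac{|y-y'|}{R}\max_{|z|=R}\big(W(y'+z)-W(y')\big)\qquad\text{for }R\ge|y-y'| .
\end{equation}
We also need the following lemma.

\begin{lemma}\label{bar}
Let $|e|=1$. Let $h\colon\R^n\to[0,\infty]$ be lower semicontinuous, with $h(e)\ge1$. Assume that $D^2\psi[\nabla\psi-\eta]\le0$ at every point $\eta$ where a $C^2$ function $\psi$ touches $h$ from below. Then $h(0)>0$.
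\end{lemma}

\begin{proof}
Write $r=|\eta-e|$. For $\psi=e\cdot\eta-3r+r^2$, the vector $\nabla\psi-\eta$ is parallel to $\eta-e$, and $D^2\psi[\nabla\psi-\eta]=2(3-r)^2>0$ for $0<r<1$. So $h-\psi$ has no finite local minimum there. Since $\psi\le h$ for $r=0$ and for $r=1$, we get
\begin{equation}\label{hlip}
h\ge\psi\ge1-4r\qquad\text{for }r\le1 .
\end{equation}

Next let $\psi=\psi(r)$ be radial, with $P=-\psi'>0$ and $S=P+r$. If $\sigma=e\cdot(\eta-e)/r$, then
\[
D^2\psi[\nabla\psi-\eta]=\psi''(S+\sigma)^2-\frac Pr(1-\sigma^2).
\]
Since $(S+\sigma)^2-(S^2-1)(1-\sigma^2)=(1+S\sigma)^2$, this quantity is positive provided that
\begin{equation}\label{rad}
S>1,\qquad\psi''(S^2-1)>P/r .
\end{equation}
For $a\ge1$ we define a curve $(r,P)$, with parameter $m>0$, by
\[
q(m)=\frac{a^2m}{(1+m)^2},\qquad P^2=2\int_0^mq,\qquad r=\frac Pm .
\]
As $q(m)/m$ decreases, $P^2>qm$. Hence $r$ decreases strictly from $a$ to $0$, while $P$ increases from $0$ to $\infty$. Let $\psi_a(r)=\int_r^aP\,dr=a^2\psi_1(r/a)$. Then $S^2=P^2(1+m)^2/m^2>a^2$, and
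\[
\psi_a''=\frac{qm^2}{P^2-qm},\qquad\psi_a''(S^2-1)=m\,\frac{a^2P^2-qm}{P^2-qm}.
\]
So \eqref{rad} holds for $0<r<a$ if $a>1$. For $a=1$ we have
\[
\psi_1(0)=\int_0^\infty r\,dP=\int_0^\infty\frac{dm}{(1+m)^2}=1,\qquad\psi_1'(0^+)=-\infty .
\]
Thus $\psi_1(r_0)<1-4r_0$ for some small $r_0$, and also $\psi_a(r_0)<1-4r_0$ for some $a>1$. By \eqref{hlip}, $\psi_a\le h$ on the boundary of $\{r_0<r<a\}$, hence also inside. In particular $h(0)\ge\psi_a(1)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay} in case (b)]
For the masses $\pm(1,1)$, \eqref{LOC} says that $\Delta_\infty U\ge0$. Since $U(0)=0$, \eqref{Fb} and \eqref{cones} give $|\delta_hf|\le|h|$ for all $f\in\F$.

Let $\G$ be the closure of $\{f(\lambda\,\cdot)/\lambda: f\in\F,\ \lambda>0\}$. This class obeys the same bound, so it is compact modulo affine functions. For any masses, its function $U$ is a continuous supremum of rescalings of the previous one. Hence it still satisfies \eqref{LOC}, by \cite[Lemma 4.2]{CIL}.

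We show that all $f\in\G$ are concave. The same argument for $-f_k$ then completes the proof. For a random vector $Y$ in $\R^n$ with finitely many values, let
\[
\J(Y)=\max_{f\in\G}\{\E f(Y)-f(\E Y)\},\qquad\langle Y,Y'\rangle=\E(Y\cdot Y'),\qquad\|Y\|^2=\langle Y,Y\rangle .
\]
The quantity $\J(Y)$ depends only on the law of $Y-\E Y$, and is positively homogeneous of degree one. Suppose by contradiction that $c_*:=\sup\J(Y)/\|Y\|>0$.

\medskip\noindent\emph{Step 1: an extremal vector.}
Subtracting affine functions, we may restrict ourselves to the compact set of $f\in\G$ with $f(0)=0$ and $|f(y)|\le C(1+|y|)^{3/2}$. By homogeneity, $c_*^2/2$ is the supremum of $\E(f(Y)-|Y|^2/2)$ over these $f$ and over centered $Y$. So $c_*<\infty$.

A maximizing sequence has bounded second moments. By uniform integrability and Fatou's lemma, a limit $f$ and a limit in law $Y$ satisfy $\E Y=0$ and $\E(f(Y)-|Y|^2/2)\ge c_*^2/2$. The mean of the vector $(Y,f(Y)-|Y|^2/2)$ lies in the convex hull of its range, so we may assume that $Y$ has finitely many values. Then necessarily $\|Y\|=c_*$ and $\J(Y)=c_*^2$.

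We replace $\G$ by $\G/c_*$, which preserves \eqref{LOC}. Now $\J\le\|\cdot\|$, and there is a centered $Z$ with $\J(Z)=\|Z\|=1$. Let $e_1,\dots,e_N$ be its values and $\theta_1,\dots,\theta_N>0$ their probabilities.

On any finite probability space, take the probabilities as masses. Then $\V$ is the Euclidean space of centered vectors, and \eqref{LOC} says that $\Delta_\infty\J\ge0$ on it. Letting $R\to\infty$ in \eqref{cones}, and recalling that centering does not increase the norm, we get for all $Y,Y'$
\begin{equation}\label{Jlip}
\J(Y)\le\J(Y')+\|Y-Y'\| .
\end{equation}
In particular $\J(Y)\ge T-\|TZ-Y\|$ whenever $Y$ and $Z$ are defined on the same space. Letting $T\to\infty$,
\begin{equation}\label{buse}
\J(Y)\ge\langle Y,Z\rangle .
\end{equation}

We claim that $|e_i|=1$ for all $i$. Take a small $\kappa>0$ and an event $A$ with $\mathbb P(A\mid Z=e_i)=\kappa|e_i|$. Let $Y=Z/|Z|$ on $A$, and $Y=0$ elsewhere. Then $\E Y=0$ and $\langle Y,Z\rangle=\kappa$. Conditioning on $A$ gives $\J(Y)\le\mathbb P(A)=\kappa\,\E|Z|$. So $\E|Z|\ge1=\|Z\|$, which proves the claim.

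\medskip\noindent\emph{Step 2: a configuration with two scales.}
Let $d_1,\dots,d_{2n}$ be the coordinate vectors and their opposites. We work on the set of pairs $(i,l)$, with $1\le i\le N$ and $0\le l\le2n$. We give it the probability $\mathbb P(i,0)=\theta_i/2$, and $\mathbb P(i,l)=\theta_i/(4n)$ for $l\ge1$. Let $\chi$ be the indicator function of $\{l=0\}$. For small $\eps>0$ put $\lambda=\eps^{-4}$, and define the centered vectors
\[
Z_{il}=e_i,\qquad Y_{i0}=0,\qquad Y_{il}=\lambda e_i+\eps^{-1}d_l\quad(l\ge1).
\]
For centered $V$ and $\zeta\in\R^n$ let
\[
W_\eps(V,\zeta)=\max_{f\in\G}\big\{\E f(Y+V)-\eps f((1-\eps)\zeta)-(1-\eps)f(-\eps\zeta)\big\}.
\]
By translation invariance, this is the function $U$ for the masses $\mathbb P(i,l)$ at the points $Y_{il}+V_{il}+\eps\zeta$ and the mass $-\eps$ at $\zeta$. In the coordinates $(V,\zeta)$, the quadratic form on tangent vectors is $\|V\|^2-\eps(1-\eps)|\zeta|^2$. So $W_\eps$ satisfies \eqref{LOC} with
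\begin{equation}\label{vel}
v=\Big(\nabla_V\Phi,\ -\frac{\nabla_\zeta\Phi}{\eps(1-\eps)}\Big).
\end{equation}
By \eqref{buse},
\begin{equation}\label{low}
W_\eps(tZ,0)=\J(Y+tZ)\ge\lambda/2+t .
\end{equation}

We now prove two upper bounds. Let $\eps\to0$, $\|V\|\to t>0$ and $\zeta\to\bar\zeta$. Then
\begin{equation}\label{up1}
W_\eps(V,\zeta)\le\lambda/2+\|V\|+O(\eps).
\end{equation}
If in addition $V\to tZ$, then for each fixed $p\in(0,1]$
\begin{equation}\label{up2}
W_\eps(V,\zeta)\le\frac\lambda2+\|V\|-\eps\Big(t-\sqrt{pt^2+(1-p)p^{-2}|\bar\zeta-te_1|^2}\Big)+o(\eps).
\end{equation}

Consider any probability $Q$ on our set such that $Q(i,l)=\theta_ip_l$ for $l\ge1$, with $p_Q:=\sum_{l\ge1}p_l>0$. Let $c_Q=(\eps p_Q)^{-1}\sum p_ld_l$. A subscript $Q$ on $\J$ or on a norm means that it is computed with $Q$. The vector $Y+c_Q\chi$ has $Q$-mean $c_Q$, and it equals its mean on $\{l=0\}$. Conditioning on $\{l\ge1\}$, we get
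\[
\J_Q(Y+c_Q\chi)\le p_Q(\lambda^2+\eps^{-2})^{1/2}\le p_Q\lambda+\eps^2.
\]
By \eqref{Jlip},
\begin{equation}\label{JQ}
\J_Q(Y+V)\le p_Q\lambda+\eps^2+\|V-c_Q\chi\|_Q .
\end{equation}

Take such a $Q$ with $p_Q=p$, and with the remaining mass $1-p$ at $(1,0)$. Setting $\bar V_l=\sum_i\theta_iV_{il}$, the $Q$-mean of $Y+V$ is
\[
(1-p)V_{10}+\sum_{l\ge1}p_l(\eps^{-1}d_l+\bar V_l)=(1-p)V_{10}+pc_Q+\sum_{l\ge1}p_l\bar V_l .
\]
The convex hull of the points $\eps^{-1}d_l+\bar V_l$ contains $B_{c/\eps}$. So we can choose the $p_l$ in such a way that this mean equals $(1-\eps)\zeta$, and then $c_Q=O(1)$.

For small $\eps$, $Q'=(\mathbb P-\eps Q)/(1-\eps)$ is a probability of the same form. The $Q'$-mean of $Y+V$ is $-\eps\zeta$. Moreover $\eps p+(1-\eps)p_{Q'}=1/2$ and $c_{Q'}=O(\eps)$. Since $W_\eps\le\eps\J_Q(Y+V)+(1-\eps)\J_{Q'}(Y+V)$, \eqref{JQ} yields
\[
W_\eps(V,\zeta)\le\lambda/2+\eps^2+\eps\|V-c_Q\chi\|_Q+(1-\eps)\|V-c_{Q'}\chi\|_{Q'} .
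\]
Here
\[
\|V-c_{Q'}\chi\|_{Q'}^2=\|V\|^2+\eps\big(\|V\|^2-\|V\|_Q^2\big)-2c_{Q'}\cdot\E(\chi V)+O(\eps^2),
\]
and \eqref{up1} follows. If $V\to tZ$, then $\E(\chi V)\to0$, and $\|V\|_Q\to t$ because $|e_i|=1$. So $\|V-c_{Q'}\chi\|_{Q'}=\|V\|+o(\eps)$. Also $\bar V_l\to0$, hence $V_{10}-c_Q\to(te_1-\bar\zeta)/p$. Thus $\|V-c_Q\chi\|_Q$ tends to the square root in \eqref{up2}, and \eqref{up2} is proved.

\medskip\noindent\emph{Step 3: a limit supersolution.}
Define
\[
G_\eps(V,\zeta)=\eps^{-1}\Big(\lambda/2+\|V\|+\sqrt\eps\,\big(\|V\|-\langle V,Z\rangle\big)-W_\eps(V,\zeta)\Big).
\]
For $t>0$, let $g(t,\bar\zeta)$ be the lower limit of $G_\eps(V,\zeta)$ as $\eps\to0$, $\|V\|\to t$ and $\zeta\to\bar\zeta$. The function $g$ is lower semicontinuous. By \eqref{up1}, $V\to tZ$ along any such sequence on which $G_\eps$ is bounded above. Hence \eqref{low} and \eqref{up2} give, for all $p\in(0,1]$,
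\begin{equation}\label{gb}
g(t,0)\le0,\qquad g(t,\zeta)\ge t-\sqrt{pt^2+(1-p)p^{-2}|\zeta-te_1|^2}.
\end{equation}
The choice $p=1$ shows that $g\ge0$.

Let $\varphi\in C^2$ touch $g$ strictly from below at $(t,\bar\zeta)$. Along a sequence $\eps\to0$, the function $G_\eps(V,\zeta)-\varphi(\|V\|,\zeta)$ has local minima at points converging to $(tZ,\bar\zeta)$. At these points $W_\eps-\Phi$ has a local maximum, where
\[
\Phi=(1+\sqrt\eps)\|V\|-\sqrt\eps\,\langle V,Z\rangle-\eps\varphi(\|V\|,\zeta).
\]
By \eqref{vel}, the velocity is
\[
v=\Big((1+\sqrt\eps-\eps\varphi_t)\frac{V}{\|V\|}-\sqrt\eps\,Z,\ \frac{\nabla_\zeta\varphi}{1-\eps}\Big).
\]
The derivative of $\|V\|$ in this direction tends to $1$. Its second derivative is $\eps\|Z^\perp\|^2/\|V\|=o(\eps)$, where $Z^\perp$ is the component of $Z$ orthogonal to $V$. Dividing \eqref{LOC} by $\eps$ and passing to the limit, we obtain
\begin{equation}\label{ES}
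D^2\varphi[(1,\nabla_\zeta\varphi)]\le0\qquad\text{at }(t,\bar\zeta).
\end{equation}

So $g$ is a viscosity supersolution of \eqref{ES}, and so is $g(at,a\zeta)/a$ for each $a>0$. The lower semicontinuous envelope of the infimum over $a$ is again a supersolution, and has the form $t\,h(\zeta/t)$. For $\varphi=t\psi(\zeta/t)$ and $\eta=\zeta/t$, the left hand side of \eqref{ES} equals $t^{-1}D^2\psi[\nabla\psi-\eta]$. The bounds \eqref{gb} are homogeneous and continuous, so they give $h\ge0$, $h(0)=0$, and $h(e_1)\ge1-\sqrt p$ for all $p\in(0,1]$. This contradicts Lemma \ref{bar}.
\end{proof}

\subsection{The estimate for viscosity solutions}
Let $\K_s$ be the set of $1$-Lipschitz functions in $\HH_s(1,4/\beta)$.

\begin{proposition}\label{iter}
The estimate
\begin{equation}\label{sec}
|\delta_hu(0)|\le C|h|^{1+\alpha}\qquad\text{for }|h|\le1
\end{equation}
holds for $u\in\K_s$ in each of the following cases.
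\begin{itemize}
\item[(a)] $n=2$ and $|u-e\cdot x|\le\eps_0$ in $B_2$, for a unit vector $e$. Here $\eps_0,\alpha,C>0$ depend only on $s$.
\item[(b)] $s\ge s_1$. Here $s_1<1$ and $\alpha,C>0$ depend only on $n$.
\end{itemize}
\end{proposition}

\begin{proof}
For an integer $k$, let
\[
\alpha=1/k,\qquad r_0=2^{-k^2},\qquad\eps_0=r_0^2/4,\qquad s_1=1-1/k .
\]
Let $M=1$ in case (a), and $M=2r_0^{-\alpha}$ in case (b). We claim that, for some large $k$, every $u$ as in the statement satisfies
\begin{equation}\label{ind}
\omega(r):=\sup\{|\delta_hu(x)|:\ |x|\le\sqrt r,\ |h|\le r\}\le Mr^{1+\alpha}\qquad\text{for all dyadic }r\le1 .
\end{equation}
This implies \eqref{sec}. By the choice of $\eps_0$ and $M$, it holds for $r\ge r_0$.

If the claim is false, then for each large $k$ we have a function $u$ and a largest dyadic $r<r_0$ violating \eqref{ind}, at some point $x$. Put
\[
f_k(y)=\frac{u(x+ry)}{4Mr^{1+\alpha}},\qquad L_k=r^{-\alpha}\ge2^k,\qquad R_k=\frac{1}{8\sqrt r}.
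\]
Then $f_k$ is $L_k$-Lipschitz and $\sup_{|h|\le1}|\delta_hf_k(0)|>1/4$. If $y\pm h\in B_{2R_k}$, then $|x+ry|\le\sqrt{2r}$. Applying \eqref{ind} at a dyadic scale between $\max\{2r,r|h|\}$ and $2r(1+|h|)$, we get $|\delta_hf_k(y)|\le(1+|h|)^{1+\alpha}$. By \eqref{scal}, $f_k\in\HH_s(R_k,Cr^{\beta-\alpha})$. So the sequence is admissible for large $k$. In case (b) this contradicts Theorem \ref{decay}.

In case (a), we use \eqref{march} and \eqref{ind}, summing over dyadic $r'$:
\[
\frac{u(x+re)-u(x)}{r}\ge\frac{u(x+r_0e)-u(x)}{r_0}-\sum_{r\le r'<r_0}\frac{\omega(2r')}{2r'}\ge1-r_0-Ck2^{-k}\ge\frac12 .
\]
Hence $f_k(e)-f_k(0)\ge L_k/8$, and Theorem \ref{decay} is contradicted again.
\end{proof}

\begin{theorem}\label{thmmain}
Assume that $n=2$ and $s\in(1/2,1)$, or that $n\ge2$ and $s\in[s_1(n),1)$. If $|\frin u|\le\Lambda$ in $B_1$ in the viscosity sense, then
\[
\|u\|_{C^{1,\alpha}(B_{1/2})}\le C\big(\|u\|_s+(1-s)\Lambda\big).
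\]
The constants $\alpha\in(0,\beta]$ and $C$ depend only on $s$ in the first case, and only on $n$ in the second.
\end{theorem}

\begin{proof}
We first show that, for $n=2$, \eqref{sec} holds for all $u\in\K_s$, with new constants. By Lemma \ref{lin} and \eqref{scal}, if $\theta=\theta(s)$ is small enough, every $u\in\K_s$ satisfies one of the following:
\[
\Lip(u;B_{2\theta^2})\le1-\theta,\qquad\text{or}\qquad\Big|\frac{u(\theta x)-u(0)}{\theta}-e\cdot x\Big|\le\eps_0\ \text{ in }B_2\text{ for a unit vector }e .
\]
We also require $\theta^{2\beta}\le1/4$. Decreasing $\alpha$, we may assume that $\alpha\le\beta$ and $1-\theta\le\theta^{2\alpha}$.

Let $u_j=u(\theta^{2j}\,\cdot)/(\theta^{2j}(1-\theta)^j)$. By \eqref{scal}, if $u_j\in\K_s$ satisfies the first alternative, then $u_{j+1}\in\K_s$. Let $J\le\infty$ be the first index at which this alternative fails. For $j\le J$ and $\theta^{2j+2}<|h|\le\theta^{2j}$,
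\[
|\delta_hu(0)|\le2(1-\theta)^j|h|\le2\theta^{-2}|h|^{1+\alpha}.
\]
If $J<\infty$, Proposition \ref{iter} applies to $(u_J(\theta\,\cdot)-u_J(0))/\theta\in\K_s$. For $|h|\le\theta^{2J+1}$ it gives
\[
|\delta_hu(0)|\le C(1-\theta)^J\theta^{-(2J+1)\alpha}|h|^{1+\alpha}\le C\theta^{-1}|h|^{1+\alpha}.
\]
So \eqref{sec} holds on all of $\K_s$, in both cases of the theorem.

Now let $u$ be as in the statement, and set $\mathcal N=\|u\|_s+(1-s)\Lambda$. By \eqref{trunc} and Theorem \ref{thmlip}, $u(x_0+\cdot/16)/(C\mathcal N)\in\K_s$ for every $x_0\in B_{5/8}$. Hence $|\delta_hu(x_0)|\le C\mathcal N|h|^{1+\alpha}$ for $|h|\le1/16$. The characterization of $C^{1,\alpha}$ by second differences \cite[Chapter V]{St} concludes the proof.
\end{proof}

\begin{corollary}\label{cor}
(i) Let $n$, $s$ and $\alpha$ be as in Theorem \ref{thmmain}. If $\frin u=0$ in $\R^n$ and $u(x)=o(|x|^{1+\alpha})$ at infinity, then $u$ is affine.

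(ii) Let $s_k\to1^-$, and let $u_k$ be uniformly bounded in $\R^n$, with $(-\Delta)^{s_k}_\infty u_k=0$ in $B_1$. Then a subsequence converges in $C^1(\overline{B_{1/2}})$ to an infinity harmonic function.
\end{corollary}

\begin{proof}
(i) The functions $u_R=u(R\,\cdot)/R^{1+\alpha}$ are solutions, and $\|u_R\|_s\to0$ as $R\to\infty$. So the $C^\alpha$ seminorm of $\nabla u$ in $B_{R/2}$ tends to $0$.

(ii) Compactness follows from Theorem \ref{thmmain}. Let $\varphi$ touch the limit strictly from above at $x$, with $\nabla\varphi(x)\ne0$. At nearby contact points $x_k\to x$, with gradient directions $\nu_k$, and for a small fixed $T$, the equation gives $\int_0^T\delta_{\rho\nu_k}\varphi(x_k)\,d\mu_{s_k}\ge-O(1-s_k)$. Hence $\Delta_\infty\varphi(x)\ge0$. Contact from below is treated in the same way.
\end{proof}

\begin{remark}\label{aron}
Aronsson's solution $|x_1|^{4/3}-|x_2|^{4/3}$ \cite{Ar} has the nonlocal analogue
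\[
u(x)=|x_1|^\gamma-|x_2|^\gamma,\qquad\gamma=\frac{4s}{2s+1}\in(1,s+1/2).
\]
Indeed, let $\phi=|\cdot|^\gamma$. By homogeneity and convexity, $\int_0^\infty\delta_{\rho\phi'(a)}\phi(a)\,d\mu_s$ equals a constant $\kappa>0$ for all $a\ne0$, and it vanishes for $a=0$. Therefore
\[
\int_0^\infty\delta_{\rho\nabla u(x)}u(x)\,d\mu_s=\kappa\big(\chi_{\{x_1\ne0\}}-\chi_{\{x_2\ne0\}}\big).
\]
No $C^2$ function touches $u$ from above on $\{x_1=0\}$, or from below on $\{x_2=0\}$. So $\frin u=0$ in $\R^n$ in the viscosity sense. Consequently $\alpha\le(2s-1)/(2s+1)$ in Theorem \ref{thmmain}.

At $x=(1,0,\dots,0)$, convexity also gives $\mathscr M_r^{s,\infty}u(x)-u(x)\ge c(s)r^{2s}$ for $r\le1$, with $c(s)>0$. Thus, in the range of Theorem \ref{thmmain}, the mean \eqref{mean} can be evaluated on the solution itself, but the expansion of \cite{BS} need not hold pointwise.
\end{remark}

\appendix
\section{Useful estimates}\label{app}

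By telescoping, any function $f$ satisfies
\begin{equation}\label{march}
f(x+h)-f(x)=2^{-j}\big(f(x+2^jh)-f(x)\big)-\sum_{i=0}^{j-1}2^{-i-1}\delta_{2^ih}f(x+2^ih).
\end{equation}

\begin{proposition}\label{whit}
Let $R\geq1$ and $f\in C(\overline{B_R})$, with $|\delta_hf|\le(1+|h|)^{1+\beta}$ wherever defined. Then $|f(y)-\ell(y)|\le C(1+|y|)^{1+\beta}$ for some affine function $\ell$.
\end{proposition}

\begin{proof}
Let $1\le r\le R$ and $M=(1+r)^{1+\beta}$. On a segment in $\overline{B_r}$, $f$ differs from its linear interpolant by at most $M$. To see this, use the second difference centered at a point of maximal deviation and reaching the nearest endpoint. By induction on faces, $f$ is within $nM$ of an affine function $\ell_r$ on an inscribed regular simplex, which contains $B_{r/n}$. Using $f(2y)=2f(y)-f(0)+\delta_yf(y)$ a bounded number of times, we get $|f-\ell_r|\le CM$ in $B_r$.

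Comparing $\ell_r$ and $\ell_{r'}$ on $B_r$, for $r\le r'\le2r$, and summing over dyadic radii, we obtain the claim with $\ell=\ell_1$.
\end{proof}

\begin{proposition}\label{mixed}
Let $g\colon\R\to\R$ satisfy $|\delta_hg|\le|h|^\beta+|h|$. Then, for $0<|z|\le|\zeta|$,
\[
|g(z+\zeta)-g(z)-g(\zeta)+g(0)|\le C|z|^\beta+C|z|\log(2+|\zeta|).
\]
\end{proposition}

\begin{proof}
Apply \eqref{march} to $f=g(\cdot+\zeta)-g$, with $x=0$, $h=z$, and the least $j$ such that $2^j|z|\ge1+|\zeta|$. The increment $f(2^jz)-f(0)$ is the difference of two second differences of $g$, with steps $(2^jz\pm\zeta)/2$. So the first term is $O(|z|)$, and the sum is $O(|z|^\beta+j|z|)$. Finally, $j|z|\le C|z|^\beta+C|z|\log(2+|\zeta|)$.
\end{proof}

\begin{proposition}
If $2s-1\ge2\beta$, then
\begin{equation}\label{A1}
\int_0^\infty\big(|1+\rho|^\beta+|1-\rho|^\beta-2\big)\,d\mu_s\le-c(\beta)<0 .
\end{equation}
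Moreover, if $b>0$ is small enough, depending on $s$, then
\begin{equation}\label{A2}
I(b):=\int_0^\infty\big(|1+b\rho|\,|1+\rho|^b+|1-b\rho|\,|1-\rho|^b-2\big)\,d\mu_s<0 .
\end{equation}
\end{proposition}

\begin{proof}
Let $a_\pm=|1\pm\rho|^{2s-1}$. Since $|x|^{2s-1}$ is a multiple of the fundamental solution of $(-\Delta)^s$ on $\R$, we have $\int_0^\infty(a_++a_--2)\,d\mu_s=0$.

Let $\kappa=\beta/(2s-1)\in[\beta,1/2]$. By concavity, $a_\pm^\kappa\le1+\kappa(a_\pm-1)$, with a gap of at least $c(\beta)\rho^2$ for $\rho\le1/2$. Integrating, we get \eqref{A1}.

For $b\le\beta$, the integrand of $I(b)/b$ is bounded in absolute value by $C\rho^2$ when $\rho\le1/2$, and by $C\rho^\beta(\rho+|\log|1-\rho||)$ when $\rho\ge1/2$. By dominated convergence,
\[
\lim_{b\to0^+}\frac{I(b)}b=\int_0^\infty\log|1-\rho^2|\,d\mu_s=\frac1{2s-1}\int_0^\infty(\log a_++\log a_-)\,d\mu_s .
\]
This is negative, because $\log a<a-1$ for $a\ne1$.
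\end{proof}

\end{document}
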